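\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem,fullpage}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{facts}[thm]{Facts}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{example}[thm]{Example}
\newtheorem*{rem*}{Remark}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Dim}{Dim}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\Bim}{\mathsf{Bim}}
\newcommand{\wt}{\widetilde}
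\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{#1:}\ }

\begin{document}
\title{Classification of amenable inclusions of arbitrary $\rm II_1$ multifactors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bischoff, Charlesworth, Evington, Giorgetti and Penneys classified finite depth inclusions of hyperfinite $\rm II_1$ multifactors by the standard invariant and the Markov trace. We remove hyperfiniteness and weaken finite depth to amenability.

We give a complete invariant, up to approximately inner isomorphism, for connected finite index inclusions of arbitrary $\rm II_1$ multifactors with amenable standard invariant. We do not assume central freeness, approximate innerness, or the McDuff property. The new part of the invariant records the centrally trivial bimodules exactly, and the other bimodules only asymptotically and without their tensor products with each other.

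For approximately inner inclusions we also determine the range of the invariant.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Popa proved that a hyperfinite $\rm II_1$ subfactor of finite depth, and more generally a strongly amenable one, can be recovered from its standard invariant \cite{Pop90,Pop94}. For \emph{multifactors}, that is, finite direct sums of factors, one more piece of data is needed. By \cite[Thm.~A]{BCEGP}, connected finite index finite depth inclusions $A\subset B$ of hyperfinite $\rm II_1$ multifactors correspond bijectively to pairs consisting of a standard invariant and a faithful state on $Z(A)$, the restricted Markov trace.

In this article we allow arbitrary $\rm II_1$ multifactors and arbitrary amenable standard invariants. The closest earlier results are Popa's classification of approximately inner, centrally free, strongly amenable subfactors \cite{Pop95}, and Tomatsu's classification of centrally free actions of amenable tensor categories \cite{Tom}. Central freeness asks that every nontrivial simple bimodule involved act nontrivially on central sequences. It is automatic for the hyperfinite factor $R$, so \cite{Tom} and the existence theorem of \cite{HY} account for the amenable hyperfinite case. For other factors, a proper nontrivial part of the standard invariant can be centrally trivial, and these theorems do not apply.

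Fix a $\rm II_1$ factor $M$. An inclusion \emph{based at $M$} is a connected finite index inclusion $A\subset B$ of $\rm II_1$ multifactors with an identification of one summand of $A$ with $M$. A \emph{strong isomorphism} of based inclusions is an isomorphism which restricts to an approximately inner automorphism of $M$. A Morita equivalence in the sense of \cite{BCEGP} is \emph{strong} if its component at $M$ is induced by such an automorphism. The \emph{based standard invariant} is the 2-shaded unitary multitensor category $\cS$ generated by ${}_AL^2B_B$, with this generator and with the summand of the unit that belongs to $M$. The corresponding corner $\cC$ of $\cS$ comes with a \emph{representation}, by which we always mean a fully faithful unitary tensor functor $\alpha:\cC\to\Bim(M)$. We call $\cS$ \emph{amenable} if $\cC$ is.

An \emph{asymptotic intertwiner} of $M$-$M$ bimodules is a bounded sequence of right $M$-linear maps which commutes with the left action in the limit. A bimodule is \emph{centrally trivial} if each central sequence of $M$ has asymptotically the same left and right action on it. The objects of $\cC$ with centrally trivial image form the \emph{centrally trivial part} $\cD$ of $\alpha$. We call two representations $\alpha,\beta$ \emph{asymptotically equivalent} if they have the same centrally trivial part $\cD$, and there are unitary asymptotic intertwiners $u_X:\alpha(X)\to\beta(X)$, natural in $X$, such that
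\begin{itemize}
\item $u_Y$ is an actual intertwiner for $Y\in\cD$, and
\item $u_{X\otimes X'}=u_X\boxtimes u_{X'}$ whenever $X$ or $X'$ lies in $\cD$.
\end{itemize}
No compatibility with the tensor product is required when neither object lies in $\cD$.

\begin{thmalpha}\label{thm:A}
Let $M$ be any $\rm II_1$ factor with separable predual. Two inclusions based at $M$ with amenable standard invariants are strongly isomorphic if and only if there is an equivalence of their based standard invariants under which
\begin{enumerate}[label=\rm(\arabic*)]
\item the restrictions of the Markov traces to $Z(A)$ agree, and
\item the two representations on $M$ are asymptotically equivalent.
\end{enumerate}
Condition {\rm(2)} alone characterizes strong Morita equivalence.
\end{thmalpha}

Theorem \ref{thm:A} is deduced from the corresponding statement for representations.

\begin{thmalpha}\label{thm:B}
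Two representations of an amenable unitary tensor category on a $\rm II_1$ factor $M$ with separable predual are strongly isomorphic, i.e., conjugate by an approximately inner automorphism of $M$, if and only if they are asymptotically equivalent.
\end{thmalpha}

For trivial $\cD$ this is Tomatsu's theorem. For $M=R$, every automorphism is approximately inner, $\cD$ is trivial, and asymptotic equivalence means equality of the modular distortions of \cite{BCEGP}. In finite depth the distortion on $\cC$ equals $1$. Condition (2) is then empty, and we recover the uniqueness in \cite[Thm.~A]{BCEGP}.

Our last theorem extends the existence part as well. A bimodule is \emph{approximately inner} if it has an asymptotically central Pimsner--Popa basis. This holds for all dualizable bimodules over $R$. The dualizable bimodules which are both approximately inner and centrally trivial form Popa's category $\wt\chi(M)$, which Chen, Jones and Penneys showed to be braided \cite{CJP}. By \emph{characteristic data} for $\cC$ over $M$ we mean:
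\begin{itemize}
\item a function $\delta:\Irr(\cC)\to\mathbb R_{>0}$ with $\delta(Z)=\delta(X)\delta(X')$ whenever $Z\subset X\otimes X'$;
\item a full subcategory $\cD\subset\cC$, with a unitary tensor lift $s$ of the inclusion to the Drinfeld center of $\cC$, which makes $\cD$ braided;
\item a fully faithful unitary braided functor $F:\cD\to\wt\chi(M)$ with distortion $\delta|_\cD$, taken up to unitary monoidal isomorphism.
\end{itemize}

\begin{thmalpha}\label{thm:C}
Let $M$ be a McDuff $\rm II_1$ factor with separable predual, and let $\cC$ be amenable. There is a bijection
\[
\frac{\{\text{\rm Approximately inner representations }\cC\to\Bim(M)\}}{\text{\rm Strong isomorphism}}
\ \cong\
\{\text{\rm Characteristic data }(\delta,\cD,s,F)\}.
\]
Consequently, inclusions based at $M$ with amenable standard invariant and approximately inner representation, up to strong isomorphism, correspond bijectively to equivalence classes of triples consisting of an amenable based standard invariant, a faithful state on $Z(A)$, and characteristic data.
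\end{thmalpha}

Since $\wt\chi(R)$ is trivial, the first bijection of \cite[Thm.~A]{BCEGP} is the case $M=R$ in finite depth. If $M$ is not McDuff, approximately inner bimodules are centrally trivial (Lemma \ref{lem:abelian}), so only $\cD=\cC$ occurs.

\begin{rem*}
Amenability cannot be omitted from these theorems, even for $M=R$ \cite{BNP}. We determine the range of the invariant only in the approximately inner case. We do not describe it for general representations.
\end{rem*}

The proof of Theorem \ref{thm:B} follows the pattern of cohomology vanishing and intertwining developed in \cite{Con75,Ocn,EK,Mas,Tom}. In particular, \cite{Mas} treats centrally trivial parts for group actions on injective factors. In \S\ref{sec:cocycles} we prove both vanishing theorems relative to $\cD$. For the first we replace Rohlin towers by an averaging identity and a theorem of Haagerup \cite{Haa}. For the second we compress an object induced from $\cD$. We prove Theorems \ref{thm:A} and \ref{thm:B} in \S\ref{sec:classification}, and Theorem \ref{thm:C} in \S\ref{sec:range}.

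\section{Background}

Von Neumann algebras other than ultrapowers have separable preduals. Categories have countably many simple objects up to isomorphism. Subcategories are full and closed under sums, subobjects, tensor products and duals.

\subsection{Representations of unitary tensor categories}

\begin{nota}
Let $N=M\otimes B(\ell^2)$, with $\Tr(e_{11})=1$. We identify dualizable $M$-$M$ bimodules with dualizable endomorphisms of $N$, and write $(\rho,\sigma)$ for the intertwiners from $\rho$ to $\sigma$. Endomorphisms are dualizable unless we say otherwise. Define $\mu(\rho)$ by $\Tr\circ\rho=\mu(\rho)\Tr$. The \emph{distortion} of a simple $\rho$ is $d(\rho)/\mu(\rho)$, where $d$ is the statistical dimension. Distortion is inverted by duals, and it is multiplicative on the simple summands of a product of simples \cite[\S3.1]{BCEGP}.
\end{nota}

Let $\cC$ be a unitary tensor category. Choose one object, called a \emph{letter}, in each isomorphism class other than $0$ and $1$. We take the objects of $\cC$ to be the words in the letters, with $1$ the empty word. For a subcategory $\cD$, the notation $Y\in\cD$ means that all letters of $Y$ lie in $\cD$. Simple objects are taken to be letters or $1$. Fix standard solutions $r_X\in\cC(1,\bar XX)$ and $\bar r_X\in\cC(1,X\bar X)$ for letters, and nest them for words. We write $\tr$ for the spherical trace, so $\tr(1_X)=d(X)$.

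Every representation is then isomorphic to a strict one, with $\alpha_{XX'}=\alpha_X\alpha_{X'}$, $\alpha(T\otimes1)=\alpha(T)$ and $\alpha(1_X\otimes T)=\alpha_X(\alpha(T))$. Unitaries $v_X\in N$ indexed by the letters extend to words by $v_{XX'}=v_X\alpha_X(v_{X'})$. They define the \emph{perturbation}
\[
\alpha^v_X=\Ad v_X\circ\alpha_X,\qquad \alpha^v(T)=v_{X'}\alpha(T)v_X^*\qquad(T\in\cC(X,X')).
\]
Strong isomorphism means $\beta=(\theta\alpha\theta^{-1})^v$ with $\theta\in\overline{\rm Int}(M)$.

The category $\cC$ is \emph{amenable} if $\lim_n\dim\cC(1,G^{2n})^{1/2n}=d(G)$ for each self-dual object $G$. This is the Kesten criterion of \cite{HI}, and it passes to subcategories. Given a subcategory $\cD$, let $e_X\in\cC(X,X)$ be the projection onto the largest subobject belonging to $\cD$. Put
\[
d_\cD(X)=\tr(e_X),\qquad \Delta_Z(X)=d(X)-\frac{d_\cD(\bar ZXZ)}{d_\cD(\bar ZZ)}.
\]

\begin{lem}\label{lem:kesten}
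Suppose $\cC$ is amenable and $\Delta_Z(X)\ge0$ for all $Z$ and all simple $X$. For every finite $K\subset\Irr(\cC)$ and $\eta>0$ there is $Z$ with $\Delta_Z(X)<\eta$ for all $X\in K$.
\end{lem}
\begin{proof}
Let $G$ be self-dual and contain $1$ and $K$. If $\Delta_{G^n}(G^2)\ge\eta$ for all $n$, then $d_\cD(G^{2n})\le(d(G)^2-\eta)^n$. Since $d_\cD(G^{2n})\ge\dim\cC(1,G^{2n})$, this contradicts amenability. Now use additivity of $\Delta_Z$.
\end{proof}

\subsection{Asymptotic intertwiners}

Let $N^\omega=M^\omega\otimes B(\ell^2)$ be the Ocneanu ultrapower, and $E:N^\omega\to N$ the faithful normal expectation given by the weak limit. Endomorphisms extend termwise to $N^\omega$ and commute with $E$. Their intertwiners also intertwine the extensions. The asymptotic intertwiners are
\[
(\rho,\sigma)_\omega=\{a\in N^\omega: a\rho(x)=\sigma(x)a\text{ for all }x\in N\}.
\]
Any bounded sequence which intertwines $\rho$ and $\sigma$ in the strong$^*$ limit represents such an element. We have $(\id,\id)_\omega=M_\omega=M'\cap M^\omega$, whose trace we denote by $\tau$.

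The functionals $a\mapsto\Tr(a\rho(e_{11}))$ on $(\rho,\rho)_\omega$ form a faithful normal trace on the category of asymptotic intertwiners. For simple $\rho$ this trace is $\mu(\rho)E(a)$. If all simple summands of $\rho$ have the same distortion, it is therefore proportional to $\tr\circ E$, which we again denote by $\tr$.

\begin{facts}
Fix countably many endomorphisms and a countable family $a_k\in(\rho_k,\sigma_k)_\omega$. An \emph{expression} $q(a)$ is built from the $a_k$ and elements of $N$, using $*$-algebra operations and these endomorphisms. A \emph{copy} of $a$ is a family $a'_k\in(\rho_k,\sigma_k)_\omega$ with $E(q(a'))=E(q(a))$ for all $q$. Since $E$ is faithful, a copy satisfies the same equations as $a$. We use Ocneanu's reindexation lemmas \cite[Ch.~5]{Ocn} in the following form.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} Given countably many $y\in N^\omega$, there is a \emph{fast} copy, with $E(yq(a'))=E(y)E(q(a))$ and $a'_k\rho_k(y)=\sigma_k(y)a'_k$.
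\item\label{R2} Given countably many $b\in(\rho,\sigma)_\omega$, there is a \emph{slow} copy, with $b\rho(a'_k)=\sigma(a'_k)b$.
\item\label{R3} Consider a countable system of equations and non-strict trace inequalities, in unknown contractions $a_k\in(\rho_k,\sigma_k)_\omega$ and with coefficients in $N^\omega$. If each finite part has arbitrarily good approximate solutions, then the system has a solution.
\end{enumerate}
For the first two, pass to a subsequence on which the relevant ultralimits are limits, and run through it quickly or slowly. The third is a diagonal argument.
\end{facts}

If $\pi$ is a unitary representation of a unitary group $U(P)$, we write $\Av\pi(a)\xi$ for the projection of $\xi$ onto the invariant vectors. Unless stated otherwise, $P=M_\omega$. This projection is the element of least norm in the closed convex hull of the orbit. Hence finitely many such averages can be approximated simultaneously using one finitely supported probability measure $\nu$. Passing to the law of $a_1^*a_2$, with $a_1,a_2$ independent of law $\nu$, we may take the measure invariant under $a\mapsto a^*$.

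\section{Central triviality and approximate innerness}

\subsection{Centrally trivial endomorphisms}

An endomorphism $\rho$ is \emph{centrally trivial} if $\rho(z)=z$ for all $z\in M_\omega$.

\begin{lem}\label{lem:ct}
The centrally trivial endomorphisms form a subcategory. If $\rho$ is simple and not centrally trivial, then $\Av a^*x\rho(a)=0$ for all $x\in(\rho,\rho)_\omega$.
\end{lem}
\begin{proof}
In the first claim only duals need an argument. Let $\rho$ be centrally trivial, with solution $r,\bar r$, and let $z\in M_\omega$. Then $y=\bar\rho(z)-z$ commutes with $\bar\rho(N)$, and $yr=\bar\rho\rho(z)r-rz=0$. Hence $y=y\bar\rho(\bar r^*)r=0$.

For the second claim, the average $y$ satisfies $y\rho(z)=zy$ for all $z\in M_\omega$. Choose $z$ with $b=\rho(z)-z\ne0$, and take it fast relative to $y$. Then $yb=0$, so $0=E(y^*ybb^*)=E(y^*y)E(bb^*)$. Both factors are scalars, so $y=0$.
\end{proof}

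\begin{lem}\label{lem:transport}
Let $M\subset\wt M\subset M^\omega$ be separable, with $\wt N=\wt M\otimes B(\ell^2)$ invariant under all centrally trivial $\rho$. Write $\wt\rho$ for the restriction to $\wt N$.
\begin{enumerate}[label=\rm(\arabic*)]
\item $\wt\rho$ fixes $M'\cap\wt M^\omega$ pointwise.
\item If $\Phi=\lim_n\Ad u_n:M\to\wt M$ is an isomorphism, with $u_n\in U(\wt M)$, then the unitaries $\ell_\rho=\lim_n u_n\wt\rho(u_n^*)$ exist. They form a monoidal natural isomorphism from $\wt\rho$ to $\Phi\rho\Phi^{-1}$.
\end{enumerate}
\end{lem}
\begin{proof}
By central triviality, for each $\eta>0$ there are a finite $S\subset M$ and $\eta'>0$ with the following property. If $x\in M$ is a contraction with $\|[x,y]\|_2<\eta'$ for all $y\in S$, then $\|(\rho(x)-x)\rho(e_{11})\|_2\le\eta$. This implication passes to $x\in M^\omega$, which gives (1).

For (2), the elements $x=u_n^*u_m$ asymptotically commute with $M$ as $m,n\to\infty$, and
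\[
u_n\wt\rho(u_n^*)-u_m\wt\rho(u_m^*)=u_n(\wt\rho(x)-x)\wt\rho(u_m^*).
\]
Let $g\in B(\ell^2)$ be a finite rank projection. By (1), this difference tends to zero in $\|\cdot\|_2$ after multiplication by $g$ on the left or by $\rho(g)$ on the right. So $\ell_\rho$ exists as a strong$^*$ limit. The identities $\ell_\rho\wt\rho(\Phi(y))=\Phi(\rho(y))\ell_\rho$, $\ell_{\rho\rho'}=\ell_\rho\wt\rho(\ell_{\rho'})$ and $\ell_{\rho'}T=\Phi(T)\ell_\rho$, for $T\in(\rho,\rho')$, follow by taking limits.
\end{proof}

\subsection{Approximately inner endomorphisms}

The next proof uses an argument from \cite[\S2.4]{Tom}.

\begin{lem}\label{lem:comparison}
Let $\rho_1,\rho_2$ be simple. Let $Q$ be a von Neumann algebra of matrices with entries $x_{ij}\in(\rho_j,\rho_i)_\omega$ which contains the two diagonal projections, is closed under taking copies, and has $Q_{21}\ne0$. Then the center-valued traces of the diagonal projections are scalars, proportional to $\mu(\rho_1)$ and $\mu(\rho_2)$.
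\end{lem}
\begin{proof}
Let $z_1\oplus z_2$ be central, and choose $0\ne w\in Q_{21}$ fast relative to it. The elements $z_1w^*w$ and $z_2ww^*$ have the same trace, and so do $w^*w$ and $ww^*$. By \ref{R1}, $E(z_1)=E(z_2)$. The trace of $z_i$ is $\mu(\rho_i)E(z_i)$, and the claim follows.
\end{proof}

We call $\sigma$ \emph{approximately inner} if $(\id,\sigma_0)_\omega\ne0$ for each simple summand $\sigma_0$. By Lemma \ref{lem:comparison}, this is equivalent to the existence of a \emph{basis}, meaning a finite family $v_i\in(\id,\sigma)_\omega$ with $\sum v_iv_i^*=1$. Such endomorphisms form a subcategory: products of bases are bases, and duals are handled by Frobenius reciprocity.

The map $x\mapsto(v_i^*xv_j)$ identifies $(\sigma,\sigma)_\omega$ with a corner of a matrix algebra over $M_\omega$. Let $\Dim(x)\in Z(M_\omega)$ be the center-valued trace of $\sum v_i^*xv_i$. Lemma \ref{lem:comparison} gives
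\begin{equation}\label{eq:dim}
\Dim(1_\sigma)=\mu(\sigma).
\end{equation}
By comparison of projections, approximately inner endomorphisms with equal $\mu$ admit a unitary asymptotic intertwiner. Likewise, if $P\in(\sigma,\sigma)_\omega$ is a projection and $z=\Dim(P)$ is a projection, there is $U\in(\id,\sigma)_\omega$ with $U^*U=z$ and $UU^*=P$.

We recall the braiding of \cite{CJP} in this language.

\begin{lem}\label{lem:braiding}
For centrally trivial $\rho$ and approximately inner $\sigma$, there is a unique unitary $\eps(\rho,\sigma)\in(\rho\sigma,\sigma\rho)$ with $\eps(\rho,\sigma)\rho(v)=v$ for all $v\in(\id,\sigma)_\omega$. For $a\in(\sigma,\sigma')_\omega$ and $T\in(\rho,\rho')$,
\begin{align}
\eps(\rho,\sigma')\rho(a)&=a\,\eps(\rho,\sigma),&
\eps(\rho',\sigma)T&=\sigma(T)\eps(\rho,\sigma),\label{eq:epsnat}\\
\eps(\rho,\sigma\sigma')&=\sigma(\eps(\rho,\sigma'))\eps(\rho,\sigma),&
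\eps(\rho\rho',\sigma)&=\eps(\rho,\sigma)\rho(\eps(\rho',\sigma)).\label{eq:epsmult}
\end{align}
\end{lem}
\begin{proof}
Put $\eps=\sum v_i\rho(v_i^*)$. Since $\rho$ fixes $v_i^*v\in M_\omega$, this is a unitary satisfying $\eps\rho(v)=v$. That property determines it, so it does not depend on the basis. A fast copy of the basis gives $E(\eps^*\eps)=E(\eps)^*E(\eps)$, so $\eps\in N$. The identities follow from the defining property.
\end{proof}

By \cite{McD}, $M_\omega$ is of type $\rm II_1$ if $M$ is McDuff, and abelian otherwise.

\begin{lem}\label{lem:abelian}
Suppose $M_\omega$ is abelian. For $z\in M_\omega$ and $b\in(\rho,\sigma)_\omega$ we have $zb=bz$ and $b\rho(z)=\sigma(z)b$. Approximately inner endomorphisms are centrally trivial.
\end{lem}
\begin{proof}
If $\rho=\id$, we may assume $\sigma$ is approximately inner, and then $b=\sum v_i(v_i^*b)$. A slow copy of the basis gives $zb=bz$, and a fast copy gives $bz=\sigma(z)b$. This also proves the last claim. The general case reduces to this one by $b=\sigma(r^*)(b\bar r)=\bar r^*\rho(\bar\rho(b)r)$, where $r,\bar r$ is a solution for $\rho$.
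\end{proof}

\section{Cocycles relative to the centrally trivial part}\label{sec:cocycles}

In this section $\cC$ is amenable.

\begin{defn}
A family $w_X\in(\alpha_X,\beta_X)_\omega$ is \emph{natural} if $w_{X'}\alpha(T)=\beta(T)w_X$ for all $T\in\cC(X,X')$. A \emph{cocycle} from $\alpha$ to $\beta$ is a natural family of unitaries with $w_{XX'}=w_X\alpha_X(w_{X'})$. If $\alpha$ and $\beta$ agree on $\cD$, a cocycle is \emph{normalized} if $w_Y=1$ for $Y\in\cD$.
\end{defn}

A natural family is freely determined by its values on simple objects, and the cocycle conditions need only be checked on simple objects.

\subsection{Uniqueness of cocycles}

\begin{thm}[{Haagerup \cite{Haa}; see also \cite[\S2.4]{Haa16}}]\label{thm:haagerup}
For each $n$ and $\eta>0$ there is $\eta'>0$ with the following property. Let $\xi_k,\zeta_k$, $1\le k\le n$, be unit vectors in a normal Hilbert bimodule over a von Neumann algebra $P$. Suppose a family $b_i\in P$ satisfies
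\[
\sum_i b_i^*b_i=\sum_i b_ib_i^*=1,\qquad \sum_i\|b_i\xi_k-\zeta_kb_i\|^2<\eta'\quad(1\le k\le n).
\]
Then there is $a\in U(P)$ with $\|a\xi_k-\zeta_ka\|<\eta$ for all $k$.
\end{thm}

We allow cocycles with values in a larger algebra, for use in \S\ref{sec:range}.

\begin{prop}\label{prop:unique}
Let $\alpha$ be a representation of $\cC$. Let $M\subset\wt M\subset M^\omega$ be separable, with $\wt N=\wt M\otimes B(\ell^2)$ invariant under $\alpha$, and put $P=M'\cap\wt M^\omega$. Let $c_X\in\alpha_X(N)'\cap\wt N^\omega$ be natural unitaries with $c_{XX'}=c_X\alpha_X(c_{X'})$. Suppose there is a subcategory $\cD$ such that
\begin{enumerate}[label=\rm(\arabic*)]
\item $c_Y=1$ and $\alpha_Y|_P=\id$ for $Y\in\cD$;
\item $\Av a^*c_X\alpha_X(a)=0=\Av a^*\alpha_X(a)$ for simple $X\notin\cD$, the averages being over $U(P)$.
\end{enumerate}
Then there is $a\in U(P)$ with $c_X=a\alpha_X(a^*)$ for all $X$.
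\end{prop}

By Lemma \ref{lem:ct}, this applies with $\wt M=M$ to every cocycle from $\alpha$ to itself which is normalized on the centrally trivial part.

\begin{proof}
We suppress $\alpha$ on morphisms. Decomposing $X$ into simple objects gives
\begin{equation}\label{eq:av}
\Av a^*c_X\alpha_X(a)=e_X=\Av c_X\alpha_X(a)a^*.
\end{equation}
For $a\in P$ put $X\cdot a=\bar r_X^*c_X\alpha_X(a)\bar r_X\in P$. The cocycle identity gives $X\cdot(Z\cdot a)=XZ\cdot a$. Naturality gives $c_X^*\bar r_X=\alpha_X(c_{\bar X})\bar r_X$. Therefore
\begin{align*}
(X\cdot a)^*(Z\cdot a)&=\bar r_X^*\,\alpha_X\big(\alpha_{\bar X}(\bar r_Z^*)\,[a^*c_{\bar XZ}\alpha_{\bar XZ}(a)]\,\alpha_{\bar X}(\bar r_Z)\big)\,\bar r_X,\\
(Z\cdot a)(X\cdot a)^*&=\bar r_X^*c_X\,\alpha_X\big(\alpha_{\bar X}(\bar r_Z^*)\,[c_{\bar XZ}\alpha_{\bar XZ}(a)a^*]\,\alpha_{\bar X}(\bar r_Z)\big)\,c_X^*\bar r_X.
\end{align*}
By \eqref{eq:av}, both brackets average to $e_{\bar XZ}$. After averaging, $c_X$ cancels in the second line, and both lines become $\tr(e_{\bar XZ})$. Thus
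\begin{equation}\label{eq:gram}
\Av(X\cdot a)^*(Z\cdot a)=d_\cD(\bar XZ)=\Av(Z\cdot a)(X\cdot a)^*.
\end{equation}

For simple $X$, the trace-preserving expectation onto $N$ restricts to a tracial state on $\alpha_X(N)'\cap\wt N^\omega$. In its $2$-norm, for $b\in P$,
\[
\|b-c_X\alpha_X(b)\|_2^2=2\|b\|_2^2-2d(X)^{-1}\operatorname{Re}\tau(b^*(X\cdot b)).
\]
Take $b(a)=d_\cD(\bar ZZ)^{-1/2}\,Z\cdot a$. By \eqref{eq:gram},
\[
\Av b(a)^*b(a)=\Av b(a)b(a)^*=1,\qquad
\Av\|b(a)-c_X\alpha_X(b(a))\|_2^2=2\Delta_Z(X)/d(X).
\]
In particular $\Delta_Z(X)\ge0$. Fix a finite $K\subset\Irr(\cC)$. Lemma \ref{lem:kesten} now gives finite families $b_i\in P$ for which $h=\sum b_i^*b_i$ and $k=\sum b_ib_i^*$ are arbitrarily close to $1$ in $2$-norm, and $\sum\|b_i-c_X\alpha_X(b_i)\|_2^2$ is arbitrarily small for $X\in K$.

We can arrange $h=k=1$. With $g(t)=\min(1,t^{-1/2})$, replace $b_i$ by $g(k)b_ig(h)$. This changes the family by at most $\|h-1\|_2+\|k-1\|_2$ in $\ell^2(L^2P)$, and makes both sums at most $1$. The two deficits have the same center-valued trace. By \cite{KP} they equal $\sum x_j^*x_j$ and $\sum x_jx_j^*$ for some family $x_j\in P$. As $\sum\|x_j\|_2^2$ is small, we may adjoin the $x_j$ to our family.

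Apply Theorem \ref{thm:haagerup} to $\bigoplus_{X\in K}L^2(\alpha_X(N)'\cap\wt N^\omega)$, where $P$ acts on the right through $\alpha_X$, and to the vectors $1$ and $c_X$ in each summand. We obtain unitaries $a\in P$ with $\|a-c_X\alpha_X(a)\|_2$ arbitrarily small on $K$. A diagonal argument finishes the proof.
\end{proof}

\subsection{The induced object}

\begin{assumption}\label{ass}
Let $\cD$ be the centrally trivial part of $\alpha$, and let $\beta$ be a representation agreeing with $\alpha$ on $\cD$. Suppose $u_X\in(\alpha_X,\beta_X)_\omega$ are natural unitaries with $u_1=1$ and
\[
u_{YXY'}=\alpha_Y(u_X)\qquad(X\in\cC,\ Y,Y'\in\cD).
\]
In particular $\alpha$ and $\beta$ have the same distortion.
\end{assumption}

For trivial $\cD$, the next construction is the regular half-braiding on $\bigoplus_Z\alpha_Z\beta_{\bar Z}$ familiar from Longo--Rehren inclusions; see \cite{Izu,NY}. Our notation extends summand by summand to countable sums of dualizable endomorphisms.

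\begin{prop}\label{prop:induced}
Under Assumption \ref{ass}, there is a countable direct sum $W$ of approximately inner simple endomorphisms of distortion $1$, with isometries $w_X\in(\alpha_XW,W\beta_X)$ and a normal unital homomorphism $\Lambda:M_\omega\to(W,W)_\omega$, such that:
\begin{enumerate}[label=\rm(W\arabic*)]
\item\label{W1} $w_{XX'}=w_X\alpha_X(w_{X'})$, and $w_{X'}\alpha(T)=W(\beta(T))w_X$ for $T\in\cC(X,X')$.
\item\label{W2} $w_X\alpha_X(\Lambda(a))=\Lambda(a)w_X$ and $E(\Lambda(a))=\tau(a)$.
\item\label{W3} $w_Y\alpha_Y(U)=U$ for $Y\in\cD$ and $U\in(\id,W)_\omega$.
\item\label{W4} For finite $K\subset\Irr(\cC)$ and $\eta>0$, there is a nonzero projection $q\in(W,W)$ with dualizable range, commuting with $\Lambda(M_\omega)$, such that $\|w_X\alpha_X(q)w_X^*-q\|_2^2\le\eta\tr(q)$ for $X\in K$.
\end{enumerate}
The norm in \ref{W4} is taken for $\tr$ on $(W\beta_X,W\beta_X)$.
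\end{prop}

\begin{proof}
\step{Ladders}
A \emph{ladder} from $(Z_1,Z_1')$ to $(Z_2,Z_2')$ is a linear combination of morphisms
\[
x=(1_{Z_2}\otimes T)(S\otimes1_{Z_1'}),\qquad S\in\cC(Z_1,Z_2Y),\quad T\in\cC(YZ_1',Z_2'),\quad Y\in\cD.
\]
These are the morphisms in the usual model of $\cC\boxtimes_\cD\cC$, and they are closed under composition and adjoints. Put $\Psi(x)=\alpha_{Z_2}(\beta(T))\alpha(S)\in(\alpha_{Z_1}\beta_{Z_1'},\alpha_{Z_2}\beta_{Z_2'})$. Since $u_{YZ_1'}=\alpha_Y(u_{Z_1'})$,
\begin{equation}\label{eq:ladder}
\Psi(x)\,\alpha_{Z_1}(u_{Z_1'})=\alpha_{Z_2}(u_{Z_2'})\,\alpha(x).
\end{equation}
So $\Psi$ is a well-defined $*$-functor. It satisfies $\Psi(1_X\otimes x)=\alpha_X(\Psi(x))$ and $\Psi(x\otimes1_X)=\Psi(x)$. It preserves $\tr$: for simple $Y\ne1$ both traces vanish, and for $Y=1$ both are $\tr(S)\tr(T)$. By central triviality of $\alpha_Y$, both $\Psi(x)$ and $\alpha(x)$ intertwine $\alpha_{Z_1}(a)$ with $\alpha_{Z_2}(a)$ for $a\in M_\omega$.

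\step{Construction}
For $a\in M_\omega$ put $\xi_Z(a)=\alpha_Z(a)\alpha(\bar r_Z)\in(\id,\alpha_{Z\bar Z})_\omega$. Let
\[
k_{Z',Z}=(1_{Z'\bar Z'}\otimes\bar r_Z^*)(1_{Z'}\otimes e_{\bar Z'Z}\otimes1_{\bar Z})(\bar r_{Z'}\otimes1_{Z\bar Z}).
\]
This is a ladder from $(Z,\bar Z)$ to $(Z',\bar Z')$, because $e_{\bar Z'Z}$ factors through $\cD$. It is a rotation of $e_{\bar Z'Z}$, so
\begin{equation}\label{eq:ktrace}
\tr(k_{Z',Z}^*k_{Z',Z})=d_\cD(\bar Z'Z).
\end{equation}
Lemma \ref{lem:ct} gives $\Av a\,\alpha_{\bar Z'Z}(a^*)=\alpha(e_{\bar Z'Z})$, and hence
\begin{equation}\label{eq:kernel}
\alpha(k_{Z',Z})=\Av\xi_{Z'}(a)\xi_Z(a)^*.
\end{equation}
Thus the matrix $(\Psi(k_{Z',Z}))$ is positive. For each simple endomorphism $\pi$, it defines a semi-inner product on $\bigoplus_Z(\pi,\alpha_Z\beta_{\bar Z})$. Taking the Hilbert space completions as multiplicity spaces gives $W$, together with $j_Z\in(\alpha_Z\beta_{\bar Z},W)$ whose ranges span and which satisfy $j_{Z'}^*j_Z=\Psi(k_{Z',Z})$. Decomposing $\xi_Z(a)$ shows that simple $Z$ already suffice to span. So $W$ has distortion $1$.

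Define
\begin{equation}\label{eq:defw}
\Lambda(a)j_Z=j_Z\alpha_Z(a),\qquad w_X\alpha_X(j_Z)=j_{XZ}\Psi(1_{XZ\bar Z}\otimes r_X).
\end{equation}
The first formula is well defined because ladders intertwine the actions of $M_\omega$. For the second, the zig-zag identity gives $\xi_{XZ}(a)^*\alpha(1\otimes r_X)=\alpha_X(\xi_Z(a)^*)$. By \eqref{eq:kernel},
\[
(1\otimes r_X^*)(k_{XZ',XZ}\otimes1_X)(1\otimes r_X)=1_X\otimes k_{Z',Z},
\]
so $w_X$ is a well-defined isometry. The same identity shows that
\begin{equation}\label{eq:coeff}
j_{Z'}^*w_X\alpha_X(j_Z)=\Psi(x),\qquad\text{where}\quad\alpha(x)=\Av\xi_{Z'}(a)\alpha_X(\xi_Z(a)^*).
\end{equation}
This is natural in $X$. The rest of \ref{W1} and \ref{W2} follows directly from \eqref{eq:defw}.

\step{Approximate innerness and \ref{W3}}
Put $\zeta_Z(a)=\alpha_Z(u_{\bar Z})\xi_Z(a)$. By \eqref{eq:ladder} and \eqref{eq:kernel},
\begin{equation}\label{eq:zeta}
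\Av\zeta_Z(a)\zeta_Z(a)^*=\Psi(k_{Z,Z}).
\end{equation}
So the ranges of the elements $v=j_Z\zeta_Z(b)\in(\id,W)_\omega$, for $b\in U(M_\omega)$, span. Hence every simple summand of $W$ is approximately inner. For $Y\in\cD$, equations \eqref{eq:ladder} and \eqref{eq:coeff} give
\[
j_{Z'}^*w_Y\alpha_Y(v)=\alpha_{Z'}(u_{\bar Z'Y})\,\Av\xi_{Z'}(a)\,\alpha_Y\big(\xi_Z(a)^*\xi_Z(b)\big).
\]
Here $u_{\bar Z'Y}=u_{\bar Z'}$ and $\xi_Z(a)^*\xi_Z(b)\in M_\omega$, so the right side does not depend on $Y$. Thus $w_Y\alpha_Y(v)=v$. For general $U$ we get $v^*w_Y\alpha_Y(U)=\alpha_Y(v^*U)=v^*U$, which proves \ref{W3}.

\step{Proof of \ref{W4}}
Let $h=j_Zj_Z^*$, so that $\tr(h^2)=d_\cD(\bar ZZ)$. By \eqref{eq:defw}, the right partial trace over $\beta_X$ of $w_X\alpha_X(h)w_X^*$ is $j_{XZ}j_{XZ}^*$. Therefore \eqref{eq:ktrace} gives
\[
\|w_X\alpha_X(h)w_X^*-h\|_2^2=2\Delta_Z(X)\tr(h^2).
\]
By Lemma \ref{lem:kesten}, we can make $\Delta_Z$ arbitrarily small on $K$. Connes' inequality \cite{Con76} for positive operators reads
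\[
\int_0^\infty\|1_{(\sqrt t,\infty)}(h_1)-1_{(\sqrt t,\infty)}(h_2)\|_2^2\,dt\le\|h_1-h_2\|_2\,\|h_1+h_2\|_2.
\]
Sum it over $X\in K$ and compare with $\int_0^\infty\tr(1_{(\sqrt t,\infty)}(h))\,dt=\tr(h^2)$. This gives $\lambda>0$ such that $q=1_{(\lambda,\infty)}(h)$ satisfies \ref{W4}.
\end{proof}

\subsection{Existence of cocycles}

\begin{thm}\label{thm:exist}
Under Assumption \ref{ass}, there is a normalized cocycle from $\alpha$ to $\beta$.
\end{thm}
\begin{proof}
Fix $K$ and $\eta$, and let $q=1_{(\lambda,\infty)}(j_Zj_Z^*)$ be as above. Put $n=\tr(q)\ge1$. By \eqref{eq:dim}, $\Dim(q)=n$. For a projection $p\in M_\omega$ and $P=\Lambda(p)q$, properties \ref{W2} and \ref{W4} give
\begin{equation}\label{eq:almost}
\|w_X\alpha_X(P)w_X^*-P\|_2^2\le\eta\,n\,\tau(p)\qquad(X\in K).
\end{equation}

For a partial isometry $U\in(\id,W)_\omega$ with $U^*U=z$, consider
\begin{equation}\label{eq:compress}
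t_X=U^*w_X\alpha_X(U)\in(\alpha_X,\beta_X)_\omega.
\end{equation}
This family is natural by \ref{W1}, and $t_Y=z$ for $Y\in\cD$ by \ref{W3}. Moreover,
\[
t_{XX'}-t_X\alpha_X(t_{X'})=U^*w_X\alpha_X\big((1-UU^*)w_{X'}\alpha_{X'}(U)\big).
\]
Suppose $w_X\alpha_X(UU^*)w_X^*$ is close to $UU^*$ in $2$-norm for $X\in K$. Then the equations
\begin{equation}\label{eq:partial}
t_Xt_X^*=z,\qquad t_X^*t_X=\alpha_X(z),\qquad t_{XX'}=t_X\alpha_X(t_{X'})
\end{equation}
hold approximately on $K$. Since $W$ has distortion $1$, the constants in the errors depend only on $K$.

\step{Case 1, $M_\omega$ of type $\rm II_1$}
Choose a unital copy of $R$ in $M_\omega$, and a projection $p$ in it of trace $1/n$. By uniqueness of the trace on $R$, we have $\Dim(P)=\tau(p)\Dim(q)=1$. So there is an isometry $U$ with $UU^*=P$. Now \eqref{eq:almost} and \ref{R3} give the cocycle.

\step{Case 2, $M_\omega$ abelian}
Let $z_0\in M_\omega$ be a nonzero projection fixed by all $\alpha_X$. We will find a projection $z\le z_0$ with $\tau(z)\ge\tau(z_0)/8$, and a natural solution of \eqref{eq:partial} with $t_Y=z$ for $Y\in\cD$. This suffices. Indeed, $z$ commutes with $t_X$ by Lemma \ref{lem:abelian}, so $\alpha_X(z)\le z$, and comparing traces gives $\alpha_X(z)=z$. The sum over a maximal orthogonal family of such solutions is then a normalized cocycle.

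The function $m(p)=\Dim(\Lambda(p)q)\in M_\omega$ is integer valued and additive in $p$. We first compute it. Put $k=k_{Z,Z}$, $g(t)=t^{-1}1_{(\lambda,\infty)}(t)$ and $y=\alpha(g(k)\bar r_Z)$. Polar decomposition of $j_Z$ identifies $\Lambda(p)q$ with $\alpha_Z(p)\Psi(g(k)k)$. By \eqref{eq:zeta}, \eqref{eq:ladder} and Lemma \ref{lem:abelian},
\[
m(p)=\Av\zeta_Z(a)^*\alpha_Z(p)\Psi(g(k))\zeta_Z(a)=\xi_Z(p)^*y.
\]
Along the net of finite partitions of unity $(p_j)$ in $M_\omega$, the maps $x\mapsto\sum_j\alpha_Z(p_j)x\alpha_Z(p_j)$ converge in $2$-norm to $x\mapsto\Av\alpha_Z(a)x\alpha_Z(a^*)$. Hence
\[
\sum_jm(p_j)^2=y^*\sum_j\xi_Z(p_j)\xi_Z(p_j)^*\,y\ \longrightarrow\ y^*\alpha(k)y=m(1)=n.
\]

Take a fine partition. Form $p$ by including each $p_j$ independently with probability $1/(2n)$, and write $m=m(p)$. Then $\mathbb E(m)=1/2$ and $\mathbb E(m^2)\le 1/4+(2n)^{-1}\sum_jm(p_j)^2$. So for a fine enough partition,
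\[
\mathbb E\Big[\tau\big(z_0(2m-m^2)\big)-\tfrac18\tau(z_0)\tau(m)\Big]>\tfrac18\tau(z_0).
\]
Fix an outcome where the bracket exceeds $\tau(z_0)/8$. Let $f_i$ be the spectral projection where $m=i$, and put $z=z_0f_1$. Since $2m-m^2\le f_1$, we get $\tau(z)\ge\tau(z_0)/8$ and $n\tau(p)=\tau(m)\le8$. As $\Dim(zP)=z$, there is $U$ with $U^*U=z$ and $UU^*=zP$.

It remains to show that $zP$ is almost invariant. Fix $X\in K$ and put $P'=w_X\alpha_X(P)w_X^*$. Both $P$ and $P'$ have trace at most $8d(X)$ in $(W\beta_X,W\beta_X)_\omega$. By \eqref{eq:almost},
\[
\|P-P'\|_2^2\le8\eta,\qquad\|P-P'\|_1^2\le128\,d(X)\eta.
\]
Put $f_l'=W\beta_X(f_l)$ and $b_{il}=\tr(f_i\beta_X(f_l))$. Lemma \ref{lem:abelian} shows that $f_i$ and $f'_l$ are central, that $W(f_l)=f_l$, and, applied to $u_X$, that $b_{il}=\tr(f_i\alpha_X(f_l))$. The projection $f_iP$ is equivalent to $i$ copies of $f_i\in(\id,\id)_\omega$. Therefore
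\[
\tr(f_if_l'P)=i\,b_{il},\qquad \tr(f_if_l'P')=\tr(f_i\alpha_X(f_lP))=l\,b_{il}.
\]
If exactly one of $i,l$ equals $1$, then $i\le2|i-l|$. Hence
\[
\|(f_1-f_1')P\|_2^2\le2\sum_{i,l}|i-l|\,b_{il}\le2\|P-P'\|_1.
\]
Thus $w_X\alpha_X(zP)w_X^*=z_0f_1'P'$ is close to $zP$, with an error that tends to zero with $\eta$. Now \ref{R3}, with $z$ among the unknowns, gives the required solution.
\end{proof}

\section{Classification of amenable multifactor inclusions}\label{sec:classification}

\subsection{Classification of representations}

We arrange the Evans--Kishimoto intertwining \cite{EK} as an open mapping argument in the style of Effros \cite{Eff}.

\begin{proof}[Proof of Theorem \ref{thm:B}]
\step{Necessity}
Let $\beta=(\theta\alpha\theta^{-1})^v$ with $\theta=\lim\Ad a_n$. The centrally trivial parts agree. The sequences $(v_Xa_n\alpha_X(a_n^*))_n$ define a cocycle from $\alpha$ to $\beta$, whose values on $\cD$ lie in $N$ by Lemma \ref{lem:transport}. This is an asymptotic equivalence.

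\step{Sufficiency}
Perturb $\alpha$ by $u_Y$ on the letters $Y\in\cD$. Then Assumption \ref{ass} holds, both for $(\alpha,\beta,u)$ and for $(\beta,\alpha,u^*)$.

Consider the set of representations $\gamma$ with the same distortion as $\alpha$. Give it the topology of pointwise strong$^*$ convergence of $\gamma_X(x)$ and $\gamma(T)$. Since the scaling constants $\mu(\gamma_X)$ are fixed, this topology is metrizable, and $(\gamma,x)\mapsto\gamma_X(x)$ is jointly continuous for bounded $x$. The Polish group $U(N)^{\rm letters}\rtimes\overline{\rm Int}(M)$ therefore acts continuously by $(v,\theta)\gamma=(\theta\gamma\theta^{-1})^v$. Let $G$ be the closure of the subgroup
\[
G_1=\{(v,\Ad a): a\in U(M),\ v_Y=\alpha_Y(a)a^*\text{ for all letters }Y\in\cD\}.
\]
If $\gamma$ agrees with $\alpha$ on $\cD$, then $G_1\gamma$ is the set of perturbations $\gamma^v$ with $v=1$ on $\cD$. In particular, the elements of $G\gamma$ still agree with $\alpha$ on $\cD$. Lifting the cocycles of Theorem \ref{thm:exist} to sequences of unitaries shows that $G_1\alpha$ and $G_1\beta$ have the same closure $O$.

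We claim that for $\gamma\in G\alpha\cup G\beta$ and every neighborhood $V$ of $1$ in $G$,
\begin{equation}\label{eq:open}
\overline{V\gamma}\text{ is a neighborhood of $\gamma$ in $O$.}
\end{equation}
Since $G_1\gamma$ is dense in $O$, a failure gives $\gamma^{v(n)}\to\gamma$ with $v(n)=1$ on $\cD$ and $\gamma^{v(n)}\notin V\gamma$. The sequence $v(n)$ defines a normalized cocycle from $\gamma$ to itself. By Proposition \ref{prop:unique}, it equals $a\gamma_X(a^*)$ for a central sequence of unitaries $a=(a_n)$. The elements
\[
\big((v_X(n)\gamma_X(a_n)a_n^*)_X,\ \Ad a_n\big)\in G_1
\]
tend to $1$ along $\omega$ and carry $\gamma$ to $\gamma^{v(n)}$. This contradiction proves \eqref{eq:open}.

Fix a metric on $O$, and a complete metric on $G$ with open balls $B(g,t)$. We construct $g_n,h_n\in G$ such that $h_n\beta$ lies in the interior of $\overline{B(g_n,2^{-n})\alpha}$. For $n=0$ use \eqref{eq:open} and density of $G\beta$. Given $g_n,h_n$, use \eqref{eq:open} at $h_n\beta$ to find $g_{n+1}\in B(g_n,2^{-n})$ with $g_{n+1}\alpha\in\overline{B(h_n,2^{-n})\beta}$. Then use \eqref{eq:open} at $g_{n+1}\alpha$ to find $h_{n+1}\in B(h_n,2^{-n})$ which satisfies the inductive condition, with $h_{n+1}\beta$ within $2^{-n}$ of $g_{n+1}\alpha$. The limits $g,h$ satisfy $g\alpha=h\beta$. So $\alpha$ and $\beta$ are strongly isomorphic.
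\end{proof}

\begin{example}
Let $\alpha,\beta$ be outer actions of a countable amenable group on any $\rm II_1$ factor. Suppose they have the same centrally trivial subgroup $H$, agree on $H$, and satisfy $\beta_g\alpha_g^{-1}\in\overline{\rm Int}(M)$. For $h\in H$ and a unitary $u\in(\alpha_g,\beta_g)_\omega$, the element $\nu(h,g)=\alpha_h(u)u^*\in M_\omega$ does not depend on $u$. By \ref{R1} it is a scalar. If $\nu=1$, then choosing $u$ constant on cosets of $H$ gives an asymptotic equivalence, so the actions are cocycle conjugate by an approximately inner automorphism.
\end{example}

\subsection{From representations to inclusions}

\begin{prop}\label{prop:inclusions}
Fix a based standard invariant $\cS$ with corner $\cC$.
\begin{enumerate}[label=\rm(\arabic*)]
\item Every representation of $\cC$ on $M$ comes from an inclusion based at $M$ with standard invariant $\cS$. The restriction of its Markov trace to $Z(A)$ can be any faithful state.
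\item Suppose the representations of two such inclusions are conjugate by an automorphism $\theta$ of $M$. Then there is a Morita equivalence between the inclusions whose component at $M$ is induced by $\theta$. If the states on $Z(A)$ agree, there is an isomorphism of inclusions extending $\theta$.
\end{enumerate}
\end{prop}
\begin{proof}
Number the summands of the unit of $\cS$ so that $\cC=\cS_{11}$. Choose simple objects $Z_k\in\cS_{1k}$, with $Z_1=1$. Then $\cS$ is the category of bimodules in $\cC$ over the Q-systems $Z_k\bar Z_k$, and realizing these Q-systems extends a representation $\alpha$ of $\cC$ to a representation of $\cS$ on a $\rm II_1$ multifactor \cite{GY,CHJP}. In any other extension, the image of $Z_k$ is an invertible bimodule between the realization of $\alpha(Z_k\bar Z_k)$ and the $k$-th factor. These bimodules give an isomorphism between the two extensions which is trivial at $M$.

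The generator of $\cS$ is sent to a bimodule ${}_AH_{B_0}$. The inclusion of $A$ in the commutant $B$ of the right $B_0$-action has standard invariant $\cS$, since $H$ is an invertible $B$-$B_0$ bimodule. Isomorphic representations of $\cS$ give Morita equivalent inclusions.

It remains to follow the trace. The vector $\tau$ of Markov traces of the minimal central projections of $A$ is the Frobenius--Perron eigenvector of $T\wt T$, where $T$ and $\wt T$ are the trace matrices of \cite[\S2.3]{BCEGP}. Consider the Morita equivalence induced by a right $A$-module with dimension vector $(\rho_i)$. The distortion formula of \cite[\S5.2]{BCEGP} says that the new trace matrices are
\[
T'_{ij}=\rho_iT_{ij}/c_j,\qquad \wt T'_{ji}=c_j\wt T_{ji}/\rho_i,\qquad c_j=\textstyle\sum_i\rho_iT_{ij}.
\]
Hence $\tau'_i$ is proportional to $\rho_i\tau_i$. So the vectors $\rho$ with $\rho_1=1$ correspond bijectively to the faithful states $\tau'$. This proves (1). If $\rho_1=1$ and $\tau'=\tau$, then all $\rho_i=1$. The module is then $L^2A$, and the Morita equivalence comes from an isomorphism. This proves (2).
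\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
A strong Morita equivalence induces an equivalence of based standard invariants and a strong isomorphism of the representations on $M$. An isomorphism also preserves the Markov trace. So Theorem \ref{thm:B} gives necessity. Sufficiency follows from Theorem \ref{thm:B} and Proposition \ref{prop:inclusions}(2).
\end{proof}

\section{Approximately inner representations}\label{sec:range}

In this section $M$ is McDuff and $\cC$ is amenable. The lift $s$ in the characteristic data is a family of unitaries $s_{Y,X}\in\cC(YX,XY)$, natural in $Y\in\cD$ and $X\in\cC$, with
\[
s_{Y,XX'}=(1\otimes s_{Y,X'})(s_{Y,X}\otimes1),\qquad s_{YY',X}=(s_{Y,X}\otimes1)(1\otimes s_{Y',X}).
\]
That $F$ is braided means $F(s_{Y,Y'})=\eps(F_Y,F_{Y'})$. To an approximately inner representation $\alpha$ we assign its distortion $\delta$, its centrally trivial part $\cD$, the functor $F=\alpha|_\cD$, and the lift determined by $\alpha(s_{Y,X})=\eps(\alpha_Y,\alpha_X)$. By Lemmas \ref{lem:transport} and \ref{lem:braiding}, these are characteristic data, and they depend only on the strong isomorphism class of $\alpha$.

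\subsection{Uniqueness of approximately inner representations}

\begin{prop}\label{prop:aiunique}
Approximately inner representations with the same characteristic data are strongly isomorphic.
\end{prop}
\begin{proof}
After a perturbation, $\alpha$ and $\beta$ agree on $\cD$. By Theorem \ref{thm:B} it suffices to verify Assumption \ref{ass}. For this we only need natural unitaries with $u_1=1$ and $u_{XY}=u_X$ for $Y\in\cD$, because \eqref{eq:epsnat} then gives
\[
u_{YX}=\beta(s_{Y,X})^*u_{XY}\alpha(s_{Y,X})=\eps(\alpha_Y,\beta_X)^*u_X\eps(\alpha_Y,\alpha_X)=\alpha_Y(u_X).
\]

We work on each indecomposable summand of $\cC$ as a right $\cD$-module, taking $u=1$ on $\cD$. Let $X$ be a simple object of such a summand. Let $Q$ be the algebra of asymptotic self-intertwiners of $\alpha_X\oplus\beta_X$ which commute with $\alpha(T)\oplus\beta(T)$ for all $T\in\cC(XY,XY')$ and $Y,Y'\in\cD$. A unitary $u_X\in Q_{21}$ extends to the whole summand by $u_Z=\beta(T)^*u_X\alpha(T)$, where $T:Z\to XY$ is an isometry. Since $\mu(\alpha_X)=\mu(\beta_X)$, Lemma \ref{lem:comparison} reduces us to proving $Q_{21}\ne0$.

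Choose nonzero $v\in(\id,\alpha_X)_\omega$ and $v'\in(\id,\beta_X)_\omega$, with $v'$ fast relative to the expressions in $v$ used below. Let $(a_Z)$ be the natural family with $a_X=v'v^*$ which vanishes on the other simple objects. Define the finite sums
\[
\bar a_Z=\sum_{Y\in\Irr(\cD)}d(Y)\,\beta(1_Z\otimes\bar r_Y^*)\,a_{ZY}\,\alpha(1_Z\otimes\bar r_Y).
\]
Then $\bar a_{ZY'}=\bar a_Z$ for $Y'\in\cD$. This is the usual handle slide. Decompose $Y'Y$ by orthonormal bases of isometries $S:Y''\to Y'Y$ with $Y''$ simple. Their Frobenius transforms $S^\sharp:\bar Y\to\bar Y''Y'$ satisfy $\sum_{Y,S}d(Y)S^\sharp S^{\sharp*}=d(Y'')$, which turns the sum over $Y$ into the same sum over $Y''$. Thus $\bar a_X\in Q_{21}$.

The trace of $a_X^*\bar a_X$ is a sum of terms
\[
d(Y)\,E(v'^*\beta(T)^*v')\,E(v^*\alpha(T)v),\qquad T\in\cC(X,X\bar Y),
\]
by \ref{R1}. The last factor lies in $(\id,\alpha_{\bar Y})$, so only $Y=1$ contributes. That term is $\tau(v'^*v')\tau(v^*v)>0$.
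\end{proof}

\subsection{Existence of approximately inner representations}

Fix characteristic data $(\delta,\cD,s,F)$. By \cite{HY}, every amenable unitary tensor category has a representation on $R$. Tensoring each simple object with a suitable member of a trace-scaling flow on a second hyperfinite factor, we may assume that its distortion is $\delta$. Over $R$, all dualizable bimodules are approximately inner, and the unit is the only centrally trivial simple one \cite{MT}. Using $M\cong M\otimes R$, we obtain an approximately inner representation $\kappa$ of $\cC$ on $M$ with distortion $\delta$ and trivial centrally trivial part. It fixes pointwise a unital copy of $R$ in $M_\omega$, which comes from the first tensor factor.

We will adjoin to $N$ unitaries which identify $\kappa|_\cD$ with $F$, and then show that the resulting algebra is again isomorphic to $N$.

\begin{lem}\label{lem:equivariant}
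There is a cocycle $(t_Y)_{Y\in\cD}$ from $\kappa|_\cD$ to $F$ such that
\begin{equation}\label{eq:equiv}
\kappa_X(t_Y)\kappa(s_{Y,X})=\eps(F_Y,\kappa_X)t_Y\qquad(X\in\cC,\ Y\in\cD).
\end{equation}
\end{lem}
\begin{proof}
By \eqref{eq:dim}, the representations $\kappa|_\cD$ and $F$ of $\cD$ satisfy Assumption \ref{ass}, relative to the trivial subcategory. Let $W,w,j,q$ be as in Proposition \ref{prop:induced}. For $X\in\cC$ and $Z,Z'\in\cD$ put
\[
b_X^{Z,Z'}=\kappa(s_{Z,X})\kappa_Z(\eps(F_{Z'},\kappa_X))\in(\kappa_ZF_{Z'}\kappa_X,\kappa_X\kappa_ZF_{Z'}).
\]
This is natural in all three variables. So $b_Xj_Z=\kappa_X(j_Z)b_X^{Z,\bar Z}$ defines unitaries $b_X\in(W\kappa_X,\kappa_XW)$, natural in $X$. They satisfy $b_Xq=\kappa_X(q)b_X$ and $b_{XX'}=\kappa_X(b_{X'})b_X$. Moreover,
\begin{equation}\label{eq:compat}
\kappa_X(w_Y)\kappa(s_{Y,X})\kappa_Y(b_X)=b_XW(\eps(F_Y,\kappa_X))w_Y.
\end{equation}
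Indeed, by \eqref{eq:epsmult} and \eqref{eq:defw}, both sides send $\kappa_Y(j_Z)$ to $\kappa_X(j_{YZ})b_X^{YZ,\bar Z\bar YY}\Psi(1\otimes r_Y)$.

Run Case 1 of Theorem \ref{thm:exist} with $p$ in the copy of $R$ fixed by $\kappa$. Then $UU^*=pq$ and $b_Xpq=\kappa_X(pq)b_X$. Hence $U^*b_X^*\kappa_X(U)$ is a cocycle from $\kappa$ to itself. By Proposition \ref{prop:unique} it equals $a\kappa_X(a^*)$. Replacing $U$ by $Ua$, we get $b_XU=\kappa_X(U)$. Now \eqref{eq:compat} shows that the elements $t_Y=U^*w_Y\kappa_Y(U)$ satisfy \eqref{eq:equiv} exactly. We include these equations when applying \ref{R3}.
\end{proof}

\begin{prop}\label{prop:aiexist}
The data $(\delta,\cD,s,F)$ are realized by an approximately inner representation.
\end{prop}
\begin{proof}
Let $\wt N=\wt M\otimes B(\ell^2)\subset N^\omega$ be generated by $N$ and the $t_Y$. It is invariant under $\kappa$ by \eqref{eq:equiv}, and under every centrally trivial endomorphism by \eqref{eq:epsnat}. Denote the restrictions by tildes. Since $F$ is braided, \eqref{eq:epsnat} and \eqref{eq:equiv} give
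\begin{equation}\label{eq:twosided}
F_Y(t_{Y'})t_Y=F(s_{Y,Y'})^*t_{Y'}\kappa_{Y'}(t_Y)\kappa(s_{Y,Y'})=t_{YY'}=t_Y\kappa_Y(t_{Y'}).
\end{equation}
So $t$ is a monoidal natural isomorphism from $\wt\kappa|_\cD$ to $\wt F$ on $\wt N$.

\step{The functor $\wt\kappa$ is fully faithful}
Put $\psi_Y=t_Y\kappa(\bar r_Y)\in(\id,F_Y\kappa_{\bar Y})_\omega$. Since $N=\kappa_Y(N)\kappa(\bar r_Y)$, we have $Nt_YN=N\psi_Y$. The cocycle identity and \eqref{eq:equiv} give $\psi_Y\psi_{Y'}\in Nt_{YY'}N$ and $t_Y^*\in Nt_{\bar Y}N$. Thus $\sum_{Y\in\Irr(\cD)}N\psi_Y$ is a dense $*$-subalgebra of $\wt N$, and each $b\in\wt N$ is determined by its coefficients $E(b\psi_Y^*)$.

Let $\rho$ be centrally trivial and $X$ simple. Suppose $b\rho(x)=\kappa_X(x)b$ for all $x\in N$. Then $E(b\psi_Y^*)\in(F_Y\kappa_{\bar Y}\rho,\kappa_X)$. By Lemma \ref{lem:braiding} and Frobenius reciprocity, this space is isomorphic to $(F_Y\rho,\kappa_{XY})$. The only centrally trivial simple object in the image of $\kappa$ is the unit. Hence
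\begin{equation}\label{eq:fourier}
E(b\psi_Y^*)\ne0\quad\Longrightarrow\quad X\cong\bar Y\ \text{ and }\ (\id,F_Y\rho)\ne0.
\end{equation}
Taking $\rho=\id$ shows that $\wt N$ is a factor, and that $(\id,\wt\kappa_X)=0$ for simple $X\ne1$. By Frobenius reciprocity, $\wt\kappa$ is fully faithful.

\step{The algebras $M$ and $\wt M$ are isomorphic}
The ultrapower $\wt N^\omega$ contains two copies of $t_Y$. We write $t_Y$ for the constant one, and $t'_Y$ for the one in $N^\omega\subset\wt N^\omega$. The natural unitaries $c_Y=t_Y'^*t_Y$ commute with $\kappa_Y(N)$. By \eqref{eq:twosided},
\[
c_Y\wt\kappa_Y(c_{Y'})=t_Y'^*\wt F_Y(t_{Y'}'^*)\,t_Y\wt\kappa_Y(t_{Y'})=c_{YY'}.
\]
For $a\in U(M_\omega)$ slow relative to $t'_Y$, we have
\[
a^*c_Y\kappa_Y(a)=a^*t_Y'^*F_Y(a)t_Y=a^*\kappa_Y(a)c_Y.
\]
For simple $Y\ne1$, Lemma \ref{lem:ct} provides convex combinations of elements $a^*\kappa_Y(a)$ of arbitrarily small norm. By \ref{R2} we may take the $a$ slow. So Proposition \ref{prop:unique} applies to the category $\cD$ and its trivial subcategory. It gives a unitary $a\in M'\cap\wt M^\omega$ with $c_Y=a\wt\kappa_Y(a^*)$. By Lemma \ref{lem:transport}(1), $\wt\kappa_Y(a^*)=t_Y^*\wt F_Y(a^*)t_Y=t_Y^*a^*t_Y$. Therefore $t'_Y=at_Ya^*$, and so $a\wt Ma^*\subset M^\omega$.

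We now use a one-sided intertwining, as in \cite[Prop.~2.3.5]{Ror}. Let $(x_i)$ and $(y_i)$ be dense in the unit balls of $M$ and $\wt M$. Inductively choose $u_n=u_{n-1}a_n^*$, with $a_n$ a unitary from a sequence representing $a$, and contractions $m_{n,i}\in M$ for $i\le n$. We require that $\|u_n^*y_iu_n-m_{n,i}\|_2<2^{-n}$, and that $a_n$ commute up to $2^{-n}$ with $x_1,\dots,x_n$ and all earlier $m_{k,i}$. Then $\Phi=\lim\Ad u_n:M\to\wt M$ exists. It is onto because $\|\Phi(m_{n,i})-y_i\|_2\le2^{1-n}$.

\step{The characteristic data}
Put $\alpha=\Phi^{-1}\wt\kappa\Phi$. It has distortion $\delta$. Let $u=(u_n)\in\wt M^\omega$. If $(v_i)$ is a basis for $\kappa_X$, then $(\wt\kappa_X(u)v_iu^*)$ is a basis for $\wt\kappa_X$. So $\alpha$ is approximately inner.

Lemma \ref{lem:transport}(2) and $\wt\kappa|_\cD\cong\wt F$ give $\alpha|_\cD\cong F$. Conversely, suppose $X$ is simple and $\rho=\alpha_X$ is centrally trivial. The same lemma gives $\wt\rho\cong\wt\kappa_X$, so $X\in\cD$ by \eqref{eq:fourier}. Thus $\cD$ is the centrally trivial part of $\alpha$.

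Finally, any $v\in(\id,\wt\kappa_X)_\omega$ equals $\sum v_i(v_i^*v)$, and $\wt F_Y$ fixes $v_i^*v\in M'\cap\wt M^\omega$. Hence $\eps(\wt F_Y,\wt\kappa_X)=\eps(F_Y,\kappa_X)$. Comparing \eqref{eq:equiv} with \eqref{eq:epsnat} for $T=t_Y$ gives $\eps(\wt\kappa_Y,\wt\kappa_X)=\kappa(s_{Y,X})$. So the lift associated with $\alpha$ is $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The map was defined at the start of this section. It is injective by Proposition \ref{prop:aiunique} and surjective by Proposition \ref{prop:aiexist}. The statement about inclusions follows from Proposition \ref{prop:inclusions}.
\end{proof}

{\footnotesize
\begin{thebibliography}{BCEGP20}
\bibitem[BCEGP20]{BCEGP} M.~Bischoff, I.~Charlesworth, S.~Evington, L.~Giorgetti, and D.~Penneys, \emph{Distortion for multifactor bimodules and representations of multifusion categories}, arXiv:2010.01067.
\bibitem[BNP07]{BNP} D.~Bisch, R.~Nicoara, and S.~Popa, \emph{Continuous families of hyperfinite subfactors with the same standard invariant}, Internat. J. Math. \textbf{18} (2007).
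\bibitem[CHJP21]{CHJP} Q.~Chen, R.~Hern\'andez Palomares, C.~Jones, and D.~Penneys, \emph{Q-system completion for $\rm C^*$ 2-categories}, arXiv:2105.12010.
\bibitem[CJP21]{CJP} Q.~Chen, C.~Jones, and D.~Penneys, \emph{A categorical Connes' $\chi(M)$}, arXiv:2111.06378.
\bibitem[Con75]{Con75} A.~Connes, \emph{Outer conjugacy classes of automorphisms of factors}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{8} (1975).
\bibitem[Con76]{Con76} A.~Connes, \emph{Classification of injective factors}, Ann. of Math. (2) \textbf{104} (1976).
\bibitem[Eff65]{Eff} E.~G. Effros, \emph{Transformation groups and $\rm C^*$-algebras}, Ann. of Math. (2) \textbf{81} (1965).
\bibitem[EK97]{EK} D.~E. Evans and A.~Kishimoto, \emph{Trace scaling automorphisms of certain stable AF algebras}, Hokkaido Math. J. \textbf{26} (1997).
\bibitem[GY20]{GY} L.~Giorgetti and W.~Yuan, \emph{Realization of rigid $\rm C^*$-bicategories as bimodules over type $\rm II_1$ von Neumann algebras}, arXiv:2010.01072.
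\bibitem[Haa89]{Haa} U.~Haagerup, \emph{The injective factors of type ${\rm III}_\lambda$, $0<\lambda<1$}, Pacific J. Math. \textbf{137} (1989).
\bibitem[Haa16]{Haa16} U.~Haagerup, \emph{On the uniqueness of the injective $\rm III_1$ factor}, Doc. Math. \textbf{21} (2016), arXiv:1606.03156.
\bibitem[HI98]{HI} F.~Hiai and M.~Izumi, \emph{Amenability and strong amenability for fusion algebras with applications to subfactor theory}, Internat. J. Math. \textbf{9} (1998).
\bibitem[HY00]{HY} T.~Hayashi and S.~Yamagami, \emph{Amenable tensor categories and their realizations as AFD bimodules}, J. Funct. Anal. \textbf{172} (2000).
\bibitem[Izu00]{Izu} M.~Izumi, \emph{The structure of sectors associated with Longo--Rehren inclusions I}, Comm. Math. Phys. \textbf{213} (2000).
\bibitem[KP70]{KP} R.~V. Kadison and G.~K. Pedersen, \emph{Equivalence in operator algebras}, Math. Scand. \textbf{27} (1970).
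\bibitem[Mas10]{Mas} T.~Masuda, \emph{Unified approach to classification of actions of discrete amenable groups on injective factors}, arXiv:1006.1176.
\bibitem[McD70]{McD} D.~McDuff, \emph{Central sequences and the hyperfinite factor}, Proc. London Math. Soc. (3) \textbf{21} (1970).
\bibitem[MT08]{MT} T.~Masuda and R.~Tomatsu, \emph{Approximate innerness and central triviality of endomorphisms}, arXiv:0802.0344.
\bibitem[NY16]{NY} S.~Neshveyev and M.~Yamashita, \emph{Drinfeld center and representation theory for monoidal categories}, Comm. Math. Phys. \textbf{345} (2016).
\bibitem[Ocn85]{Ocn} A.~Ocneanu, \emph{Actions of discrete amenable groups on von Neumann algebras}, Lecture Notes in Math., vol.~1138, Springer, 1985.
\bibitem[Pop90]{Pop90} S.~Popa, \emph{Classification of subfactors: the reduction to commuting squares}, Invent. Math. \textbf{101} (1990).
\bibitem[Pop94]{Pop94} S.~Popa, \emph{Classification of amenable subfactors of type II}, Acta Math. \textbf{172} (1994).
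\bibitem[Pop95]{Pop95} S.~Popa, \emph{Classification of subfactors and their endomorphisms}, CBMS Regional Conference Series in Mathematics, vol.~86, 1995.
\bibitem[R{\o}r02]{Ror} M.~R{\o}rdam, \emph{Classification of nuclear, simple $\rm C^*$-algebras}, Encyclopaedia Math. Sci., vol.~126, Springer, 2002.
\bibitem[Tom18]{Tom} R.~Tomatsu, \emph{Centrally free actions of amenable $\rm C^*$-tensor categories on von Neumann algebras}, arXiv:1812.04222.
\end{thebibliography}}
\end{document}
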